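\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Tb}{{\mathbb T}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\vol}{{\rm vol}}
\allowdisplaybreaks

\begin{document}

\title[Bernoullicity for free groups]{Bernoullicity of Expansive Principal Algebraic Actions of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every expansive principal algebraic action of a free group is Bernoulli, with base entropy the logarithm of the Fuglede--Kadison determinant. This answers a question of Li and Liu for free groups.
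\end{abstract}

\maketitle

\section{Introduction} \label{S-intro}

An {\it algebraic action} of a countably infinite group $\Gamma$ is an action by automorphisms of a compact metrizable abelian group $X$. It preserves the normalized Haar measure $\mu_X$, and a basic question is whether $\Gamma\curvearrowright (X, \mu_X)$ is Bernoulli.

For $\Zb$ the answer is yes whenever the action is ergodic \cite{Lind77, MT78}, and for $\Zb^d$ whenever it has completely positive entropy \cite{RS95}. Both results rest on Ornstein theory, which recognizes a Bernoulli action without exhibiting an independent generator. That theory extends to amenable groups \cite{OW87}, but breaks down beyond them. Although Bernoulli actions of sofic groups are classified by entropy \cite{Bowen10, Seward22}, they can have algebraic factors which are not Bernoulli \cite{Popa06}. For free groups, the first nontrivial Bernoulli algebraic actions were the quotients of full shifts by the constants \cite{OW87, MRV13}.

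Each $f\in M_n(\Zb\Gamma)$ defines a {\it principal algebraic action} on the Pontryagin dual $X_f$ of $(\Zb\Gamma)^n/(\Zb\Gamma)^nf$. This action is expansive exactly when $f$ is invertible in $M_n(\ell^1_\Rb(\Gamma))$ \cite{DS07, CL15}. If moreover $\Gamma$ is sofic, then its entropy is $\log\det f$, where $\det$ is the Fuglede--Kadison determinant \cite{Bowen11a, Hayes16}.

Lind and Schmidt proved that $X_f$ is Bernoulli for $f=M-a-b$ with $M\ge 3$, where $a, b$ generate a free group \cite{LS22}. Hayes showed that $X_f$ is a factor of a Bernoulli action when one coefficient of $f$ dominates the sum of the others and sits at the least point of the support for an invariant partial order \cite{Hayes21}. Li and Liu proved that this factor map is an isomorphism, and extended the result to matrices \cite{LL22}. In all these cases the isomorphism is the homoclinic map, and the entropy is the logarithm of an integer. Already $f=5-a-a^{-1}-b-b^{-1}$ is not covered. Lind and Schmidt asked whether the order condition can be dropped, noting that this was open even for free groups \cite[Section 8]{LS22}. Li and Liu asked whether $X_f$ is Bernoulli for every torsion-free $\Gamma$ and every $f\in \Zb\Gamma$ invertible in $\ell^1_\Rb(\Gamma)$ \cite[Section 1]{LL22}. We answer both questions for free groups.

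\begin{theorem} \label{T-main}
Let $\Gamma$ be a nontrivial countable free group, and let $f\in M_n(\Zb\Gamma)$ be invertible in $M_n(\ell^1_\Rb(\Gamma))$. Then $\Gamma\curvearrowright (X_f, \mu_{X_f})$ is isomorphic to the Bernoulli action with base entropy $\log\det f$.
\end{theorem}

\begin{corollary} \label{C-classification}
Two expansive principal algebraic actions $X_f$ and $X_g$ of a nontrivial countable free group are measurably isomorphic if and only if $\det f=\det g$.
\end{corollary}

\begin{corollary} \label{C-subgroup}
Let $\Gamma$ be any countably infinite group. If $f\in M_n(\Zb\Gamma)$ is invertible in $M_n(\ell^1_\Rb(\Gamma))$ and is supported in a free subgroup, then $\Gamma\curvearrowright (X_f, \mu_{X_f})$ is Bernoulli.
\end{corollary}

The constructions in the proof need auxiliary randomness, and the main difficulty is to dispense with it. The last step in doing so is the following cancellation theorem, which is not restricted to algebraic actions.

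\begin{theorem} \label{T-cancel}
Let $\Gamma$ be a nonabelian free group of finite rank, and put $Z=[0, 1]^\Gamma$. Let $X$ be a probability-measure-preserving action with a nontrivial Bernoulli direct factor, and let $B$ be a nontrivial Bernoulli action with finite base entropy. If some isomorphism $X\times Z\rightarrow B\times Z$ leaves the $Z$-coordinate unchanged, then $X$ is isomorphic to $B$.
\end{theorem}

Our substitute for the Rokhlin lemma is a self-similarity of free groups. If one deletes some vertices of the Cayley tree and reconnects the edges running through them, then the result is a disjoint union of Cayley trees. A construction made for $\Gamma$ can therefore be repeated, without error, after a little entropy has been set aside.

Several ingredients come from earlier work. First-return constructions for free groups appear in \cite{Bowen11c, MRV13}, and relative Ornstein theory was applied to nonamenable groups in \cite{Bowen12}. The category method is due to Burton and Rothstein (see \cite{BKS00}). The coboundary in Section~\ref{S-cancel} is a variant of the Ornstein--Weiss map \cite{OW87}. Lemma~\ref{L-select} adapts the sampling method of Knuth and Yao \cite{KY76}, and the recovery of spent randomness in Section~\ref{S-surgery} is the idea of bits-back coding \cite{HvC93}. Pathwise uniqueness was used to construct factor maps on trees in \cite{NSZ22}, and an $\ell^1$ contraction argument underlies \cite{LL22}.

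The question of Li and Liu remains open for general torsion-free groups. Unlike theirs, our isomorphism is not explicit, and we do not claim that it is continuous.

Section~\ref{S-prelim} collects the preliminaries. We prove Theorem~\ref{T-cancel} in Section~\ref{S-cancel}, and find a Bernoulli direct factor of $X_f$ in Section~\ref{S-direct}. Section~\ref{S-surgery} studies how $X_f$ responds to changes of the underlying graph. In Section~\ref{S-Bernoulli} we verify the remaining hypothesis of Theorem~\ref{T-cancel} and deduce Theorem~\ref{T-main}.

\section{Preliminaries} \label{S-prelim}

Until the proof of Theorem~\ref{T-main}, $\Gamma$ is the free group on $a_1, \dots, a_r$, where $2\le r<\infty$. We write $a=a_1$, $e$ for the identity, $|s|$ for the word length, and $\Gamma_R=\{s: |s|\le R\}$. Put $[n]=\{1, \dots, n\}$ and $\Tb=\Rb/\Zb$. On $\Rb^d$ we use the supremum norm $\|\cdot\|$, and on $\Tb^d$ the same symbol denotes the distance to $0$.

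\subsection{Algebraic actions} \label{S-algebraic}

Fix $f=\sum_t f_tt\in M_n(\Zb\Gamma)$ invertible in $M_n(\ell^1_\Rb(\Gamma))$, and put $h=\log\det f$. Then
$$X_f=\Big\{x\in (\Tb^n)^\Gamma: \sum_t f_tx_{st}=0 \mbox{ for all } s\in \Gamma\Big\},$$
with the action $(sx)_t=x_{s^{-1}t}$. We assume that $X_f\neq \{0\}$. There is a $c_0>0$ with
\begin{align} \label{E-decay}
\sum_t \|(f^{-1})_t\|\exp(c_0|t|)<\infty.
\end{align}
Indeed, take a finitely supported $g$ with $\|1-fg\|_1<1$. The same inequality holds in the weighted norm for small $c_0$, so the Neumann series for $f^{-1}=g(fg)^{-1}$ converges in that norm.

We call the elements of $\Gamma$ {\it sites}. A {\it wiring} is a right action $(s, t)\mapsto s\cdot t$ of $\Gamma$ on a set of sites, together with a diagonal $n\times n$ matrix with diagonal entries in $\{1, 2\}$ at each remaining site. It determines an integer matrix $F$ indexed by $\Gamma\times [n]$, given by
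$$(Fx)_s=\sum_t f_tx_{s\cdot t}$$
on the domain of the action and by the diagonal matrices elsewhere. We denote the wiring also by $F$. On the domain of the action, $F^{-1}$ is given by the same formula with $f^{-1}$ in place of $f$. Thus the absolute row and column sums of $F$ and $F^{-1}$ are bounded independently of the wiring. Put
$$X_F=\{x\in (\Tb^n)^\Gamma: Fx=0\},$$
with its Haar measure. Right multiplication on $\Gamma$ is the {\it standard wiring}, and gives $X_f$.

\begin{lemma} \label{L-Haar}
The action on $X_f$ is mixing. If wirings $F_k$ eventually agree with $F$ at each site, then $\mu_{X_{F_k}}\to \mu_{X_F}$ weakly.
\end{lemma}
\begin{proof}
A finitely supported integer row vector $m$ annihilates $X_F$ exactly when $mF^{-1}$ is integral, in which case $mF^{-1}$ is finitely supported. For the standard wiring, if $m_1+sm_2$ annihilates $X_f$ for infinitely many $s$, then letting $s\to \infty$ shows that $m_1$ does, and hence so does $m_2$. This gives mixing. For the second assertion, note that $mF_k^{-1}\to mF^{-1}$ coordinatewise, and that $m=m'F$ with $m'$ finitely supported implies $m=m'F_k$ for large $k$. Thus the Fourier coefficients converge.
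\end{proof}

\subsection{Bernoulli actions} \label{S-Bernoulli prelim}

A {\it system} is a measure-preserving action of $\Gamma$ on a standard probability space. For $0\le c<\infty$, let $B_c$ be a Bernoulli system with a finite base of entropy $c$. Put $Z=[0, 1]^\Gamma$. We identify $Z$ with its finite and countable powers whenever more independent randomness is needed.

For extensions $U$ and $V$ of a system $Y$, we write $U\cong_YV$ if there is an isomorphism {\it over $Y$}, i.e. one commuting with the maps to $Y$. In this context products are relatively independent over $Y$, and a system $U$ stands for the extension $U\times Y$. A random set, wiring, etc. over $Y$ is an equivariant measurable function on $Y$. The {\it density} of a random subset of $\Gamma$ is the probability that it contains $e$. We use the mass transport principle $\Eb\sum_s T(e, s)=\Eb\sum_s T(s, e)$ for equivariant $T\ge 0$.

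An isomorphism of $\left<a\right>$-actions can be applied separately on every coset $s\left<a\right>$. In particular, Bernoulli systems with equal base entropy are isomorphic \cite{Stepin75}. The system $Z$ is a factor of every nontrivial Bernoulli system \cite{Bowen11b}, and $B_c\cong B_{c'}$ only when $c=c'$ \cite{Bowen10}. Pulling back along a factor map $B_1\to Z$, we get
\begin{align} \label{E-invariant}
B_c\cong_ZB_{c'} \quad \Longrightarrow \quad c=c'.
\end{align}

\begin{lemma} \label{L-independent}
Let $Y$ be mixing. Let $W$ be an extension of $Y$ generated by an equivariant countably valued process $(\kappa_s)_{s\in \Gamma}$ whose coordinates are conditionally independent given $Y$. If $c=H(\kappa_e|Y)<\infty$, then $W\cong_YB_c$.
\end{lemma}
\begin{proof}
The finite truncations of the process $(\kappa_s)_{s\in \left<a\right>}$ are relatively very weak Bernoulli over the ergodic $\left<a\right>$-action $Y$. By Thouvenot's relative isomorphism theorem and its version for increasing unions \cite{Thouvenot75, Kieffer84} (see also \cite{Austin18}), this process is isomorphic over $Y$ to an independent one of entropy $c$. Apply this isomorphism on every coset.
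\end{proof}

\begin{lemma} \label{L-complement}
Let $\sL$ be a finite probability space of entropy $H$, and let $g$ be a factor of the shift on $\sL^{\left<a\right>}$ with entropy less than $c$, where $c\le H$. Apply $g$ on every coset. Then there is an isomorphism $\sL^\Gamma\cong B_c\times B_{H-c}$ under which $g$ is a function of the first coordinate.
\end{lemma}
\begin{proof}
Austin's relative weak Pinsker theorem \cite{Austin18} says that every factor of an ergodic automorphism can be enlarged, with arbitrarily small increase of entropy, to a factor over which the automorphism is relatively Bernoulli. Here the enlarged factor is Bernoulli by Ornstein's factor theorem. Add part of its complement to bring its entropy to $c$, and work on every coset.
\end{proof}

We realize every system as a shift-invariant measure on $\sA^\Gamma$, where $\sA=[0, 1]^\Nb$, and fix a compatible metric $\dist\le 1$ on $\sA^\Gamma$. On finite products we use the sum metric, and on measures the Kantorovich metric. For random elements we write $u\approx_\eta u'$ if $\Eb\,\dist(u, u')\le \eta$. Measurable maps into $\sA^\Gamma$ can be approximated in this sense by continuous ones.

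\begin{lemma} \label{L-Baire}
Let $\cJ$ be a nonempty compact set of invariant laws of triples $(u, v, y)\in U\times V\times Y$, under which $(u, y)$ and $(v, y)$ have the product laws. Suppose that for every $\eta>0$, the laws under which $v$ is within $\eta$ of a measurable function of $(u, y)$ are $\eta$-dense in $\cJ$, and that the same holds with $U$ and $V$ exchanged. Then $U\cong_YV$.
\end{lemma}
\begin{proof}
The laws under which $v$ is at expected distance less than $1/k$ from some continuous function of $(u, y)$ form an open dense subset of $\cJ$, and likewise with $u$ and $v$ exchanged. Any law in all of these sets is the graph of an isomorphism over $Y$.
\end{proof}

\subsection{Induced forests} \label{S-forest}

Let $D\subseteq \Gamma$ be a random set over $Z$ of density $\delta<1$. For $s\notin D$ put $s*a_i=sa_i^k$, where $k\ge 1$ is the least integer with $sa_i^k\notin D$. This defines a right action of $\Gamma$ on $\Gamma\setminus D$. It is free, since following a reduced word replaces each syllable $a_i^k$ by a nonzero power of $a_i$. Thus every orbit is a copy of the Cayley tree.

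For a system $U$, let $U^D$ be the extension of $Z$ obtained by putting independent copies of $U$ on these orbits. For a configuration $u$ defined at least on $\Gamma\setminus D$, put $u^\circ_t=u_{e*t}$ if $e\notin D$, and let $u^\circ$ be a fixed configuration otherwise. Conditioned on $e\notin D$, the configuration $u^\circ$ of $U^D$ has the law of $U$. A factor map $\Phi$ can be applied on each orbit, which gives a map $\Phi^D$ with $(\Phi^Du)^\circ=\Phi(u^\circ)$ when $e\notin D$. If $\Phi$ is an isomorphism over a copy of $Z$ independent of $D$, then so is $\Phi^D$.

By Lemma~\ref{L-independent} we have $(B_c)^D\cong_ZB_{(1-\delta)c}$. If $u$ is defined on all of $\Gamma$, then $u^\circ$ and $u$ agree on $\Gamma_R$ whenever $D\cap \Gamma_R=\emptyset$. Hence $u^\circ\approx_\eta u$ once $\delta$ is small in terms of $\eta$.

\section{Cancellation} \label{S-cancel}

In this section we prove Theorem~\ref{T-cancel}. The idea is to replace $Z$ by a copy which is almost a function of $X$ and costs almost no entropy.

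\begin{proof}[Proof of Theorem~\ref{T-cancel}]
Write $B=\sK^\Gamma$ with $\sK$ finite of entropy $h_0>0$. Let $\cJ$ be the closure of the set of joinings of $X$ and $B$ obtained from isomorphisms over $Z$ by forgetting the $Z$-coordinate. We shall apply Lemma~\ref{L-Baire} with $Y$ trivial.

Let $(U, V)$ be $(X, B)$ or $(B, X)$. In either case $U$ has a nontrivial Bernoulli direct factor. Fix an isomorphism $U\to V$ over $Z$, written $v=\Phi(u, z)$. We claim that for every $\eta>0$ there are another isomorphism $u\mapsto v$ over $Z$, random elements $\bar u, \bar z$, and a measurable map $\zeta: U\to Z$ such that
\begin{align} \label{E-claim}
u\approx_\eta \bar u, \qquad v\approx_\eta \Phi(\bar u, \bar z), \qquad \bar z\approx_\eta \zeta(u),
\end{align}
and $(\bar u, \bar z)$ has the law of $U\times Z$ when conditioned on some event of probability at least $1-\eta$.

The claim suffices. As $\eta\to 0$, the law of $(u, v)$ tends to the joining given by $\Phi$. Also, if $\phi$ is a continuous map close to $\Phi$, then for small $\eta$ the element $v$ is close to $\phi(u, \zeta(u))$, which is a function of $u$.

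{\bf Step 1.} Split the Bernoulli direct factor of $U$ into an infinite product of Bernoulli systems, all but possibly one of which have small base entropy. Taking a late term and using martingale convergence, we get a decomposition $U=U^-\times \sL^\Gamma$ such that $u$ is within $\eta/4$ of a function of its $U^-$-coordinate. We may take $\sL=\{-1, 0, 1\}$, with a symmetric law of entropy $0<H\le h_0$. Denote the $\sL^\Gamma$-coordinate of $u$ by $\beta$.

{\bf Step 2.} Fix an isomorphism $\Psi: U\to B$ over $Z$. Using another copy of $Z$, let $D$ contain each site independently with probability $\delta$. Apply $\Psi$, set aside the symbols on $D$, and apply $(\Psi^{-1})^D$ to the rest. This is an isomorphism over $Z$
\begin{align} \label{E-delete}
U\longrightarrow U^D\times \sK^D, \qquad u\longmapsto (u', \,\cdot\,),
\end{align}
where $\sK^D$ denotes independent symbols on $D$. By Lusin's theorem, $u'^\circ\to u$ in probability as $\delta\to 0$. The same construction applies to $V$.

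By Lemma~\ref{L-independent} we can split $\sK^D\cong_Z\sL^D\times B_{\delta(h_0-H)}$. Combine these symbols of $\sL$ on $D$ with the $\sL$-coordinates of $u'$ off $D$ to form $\tilde\beta\in \sL^\Gamma$. Then
\begin{align} \label{E-split}
U\cong_Z (U^-)^D\times \sL^\Gamma\times B_{\delta(h_0-H)},
\end{align}
with $\tilde\beta$ as the middle coordinate, and $\Pb(\tilde\beta_e\neq \beta_e)\to 0$ as $\delta\to 0$.

{\bf Step 3.} For $L, q\in \Nb$, let $g(\beta)_s\in \{\pm 1\}$ be the sign of $\sum_{j=0}^{L-1}\beta_{sa^{qj}}$. If the sum vanishes, use the first nonzero term of $(\beta_{sa^{qj}})_{j\ge 0}$. Each $g(\beta)_s$ is uniform. The probability that $g(\beta)_e\neq g(\beta)_{a^q}$ does not depend on $q$ and tends to $0$ as $L\to \infty$. Hence the entropy of $g$ along $\left<a\right>$ tends to $0$, uniformly in $q$.

The process $(\beta, \tilde\beta)$ is a factor of the Bernoulli system $U\times Z$, so its values at $e, a^q, \dots, a^{q(L-1)}$ become independent as $q\to \infty$. By the central limit theorem,
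\begin{align} \label{E-majority}
\limsup_{L\to \infty}\limsup_{q\to \infty}\Pb\big(g(\beta)_e\neq g(\tilde\beta)_e\big)\le \frac{1}{\pi}\arccos \frac{\Eb\beta_e\tilde\beta_e}{\Eb\beta_e^2}.
\end{align}
The right side tends to $0$ with $\delta$.

Put $(\partial g)_s=g_sg_{sa_2}$. The variables $(\partial g(\beta))_s$ are independent and uniform. To see this, regard each $s$ in a nonempty finite set as an edge joining the cosets $s\left<a\right>$ and $sa_2\left<a\right>$. These edges form a forest. A leaf contributes to the product of the $(\partial g(\beta))_s$ a single uniform sign, independent of all the other terms, so this product has mean zero.

Fix a factor map $\Omega: \{\pm 1\}^\Gamma\to Z$, and put
$$\zeta(u)=\Omega(\partial g(\beta)), \qquad \tilde z=\Omega(\partial g(\tilde\beta)).$$
Choose first $\delta$ small with $\delta h_0\le H$, then $L$ large, and then $q$ large. By \eqref{E-majority} and Lusin's theorem we can arrange that $\tilde z^\circ\approx_\eta \zeta(u)$, that $g$ has entropy less than $\delta h_0$, and that $\delta$ and the errors in \eqref{E-delete} for $U$ and $V$ are at most $\eta/4$.

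{\bf Step 4.} By Lemma~\ref{L-complement}, split the middle factor of \eqref{E-split} as $T\times B_{H-\delta h_0}$, where $T=B_{\delta h_0}$ determines $\tilde z$. The last two Bernoulli factors now have total entropy $(1-\delta)H$, so over $Z$ they can be converted into new independent symbols of $\sL$ on $\Gamma\setminus D$. We obtain an isomorphism over $Z$
$$U\longrightarrow U^D\times T, \qquad u\longmapsto (u'', \,\cdot\,),$$
in which $u''$ and $u'$ have the same $(U^-)^D$-coordinate. By Steps 1 and 2, $u''^\circ\approx_\eta u$.

The variable $\tilde z$ has the law of $Z$ and is independent of $u''$ and $D$. Applying $\Phi^D$ with $\tilde z$ in the role of $z$ gives an isomorphism $U^D\times T\to V^D\times T$. Finally, convert $T$ to $\sK^D$ and apply the inverse of \eqref{E-delete} for $V$. The composition is an isomorphism $U\to V$ over $Z$. It satisfies \eqref{E-claim} with $\bar u=u''^\circ$ and $\bar z=\tilde z^\circ$, the conditioning event being $e\notin D$.
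\end{proof}

\section{A Bernoulli direct factor} \label{S-direct}

In this section we prove the following.

\begin{proposition} \label{P-direct}
The system $X_f$ has a nontrivial Bernoulli direct factor.
\end{proposition}

We shall find a random set of sites at which a homoclinic point can be added or subtracted freely. Since this point may have infinite support, the rule which recognizes these sites has to discount the contributions of all the others.

Let $F$ be the standard wiring. Since $X_f\neq \{0\}$, some column $w\in \ell^1(\Gamma, \Rb^n)$ of $F^{-1}$ has $w_e$ at distance $c>0$ from $\Zb^n$. Modulo $1$ it lies in $X_f$. Put $\gamma=c/100$, and take $R$ with $\sum_{|t|>R}\|w_t\|<\gamma/2$.

\begin{lemma} \label{L-pattern}
There are $L>R$ and $y\in X_f$ such that for every $g\in \Gamma_{L+R}\setminus \{e\}$ one has $\|y_t-y_{g^{-1}t}\|\ge c/4$ for some $t\in (\Gamma_L\cap g\Gamma_L)\setminus (\Gamma_R\cup g\Gamma_R)$.
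\end{lemma}
\begin{proof}
Fix such a $g$. The set $\Gamma_L\cap g\Gamma_L$ contains a ball of radius at least $(L-R)/2-1$. The $t$ with $|t^{-1}g^{-1}t|\le R$ lie in at most $|\Gamma_R|$ cosets of the cyclic centralizer of $g$, each of which meets $\Gamma_L$ in at most $4L+1$ points. For large $L$ we can therefore choose greedily $k\ge 2^{L/3}$ points $t_i$ in $(\Gamma_L\cap g\Gamma_L)\setminus (\Gamma_R\cup g\Gamma_R)$, each at distance more than $R$ from the other $t_j$ and from all the $g^{-1}t_j$.

Let $y$ be Haar distributed. Its law is unchanged by adding $\sum_i\epsilon_it_iw$ for independent fair bits $\epsilon_i$. This changes $y_{t_i}-y_{g^{-1}t_i}$ by $\epsilon_iw_e$, up to an error of at most $\gamma$. So the probability that all $k$ of these differences are smaller than $c/4$ is at most $2^{-k}$. For large $L$ the sum of these probabilities over $g$ is less than $1$.
\end{proof}

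\begin{proof}[Proof of Proposition~\ref{P-direct}]
For $x\in (\Tb^n)^\Gamma$ put $\|x\|_L=\max_{|t|\le L}\|x_t\|$ and
$$\rho_s(x)=\min\big(\|s^{-1}x-y\|_L, \|s^{-1}x-y-w\|_L\big).$$
Let $x\in X_f$, and put $S_0(x)=\{s: \rho_s(x)\le 3\gamma\}$. Distinct points of $S_0(x)$ are more than $L+R$ apart. Otherwise, after a translation, $e$ and some $g\in \Gamma_{L+R}\setminus\{e\}$ would both belong to it, and the site $t$ of Lemma~\ref{L-pattern} would satisfy $\|y_t-y_{g^{-1}t}\|\le 7\gamma$. Note that if $s$ is more than $L+R$ away from the support of $b\in \ell^\infty_\Rb(\Gamma)$, then
\begin{align} \label{E-cross}
\Big\|s^{-1}\sum_t b_t\, tw\Big\|_L\le \frac{\gamma}{2}\|b\|_\infty.
\end{align}

Put $\varphi(x)=\min(1, \max(0, 2-\|x-y-w\|_L/\gamma))$. For $b\in [0, 1]^\Gamma$ supported in $S_0(x)$ and $s\in \Gamma$, put $x^{(s)}=x-\sum_{t\neq s}b_t\, tw$. By \eqref{E-cross} and the contraction principle, exactly one such $b$ satisfies
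\begin{align} \label{E-fixed}
b_s=\varphi(s^{-1}x^{(s)}) \quad \mbox{for all } s\in S_0(x).
\end{align}
For this $b$ put
$$S(x)=\{s\in S_0(x): \rho_s(x^{(s)})\le \gamma\}, \qquad S_1=\{s\in S_0(x): \rho_s(x^{(s)})\le 2\gamma\}.$$
Then $b$ is supported in $S_1$. For $s\in S(x)$ we have $b_s\in \{0, 1\}$, and $s^{-1}x^{(s)}$ is within $\gamma$ of $y+b_sw$ on $\Gamma_L$. The set $S(x)$ has positive density, since it contains $e$ whenever $\|x-y\|_L<\gamma/2$.

Let $b'$ agree with $b$ off $S(x)$ and take arbitrary values in $\{0, 1\}$ on $S(x)$. Put $x'=x+\sum_s(b'_s-b_s)sw\in X_f$. We claim that $b'$ solves \eqref{E-fixed} for $x'$, and that $S(x')=S(x)$. For every $s$ we have
$$x'-\sum_{t\neq s}b'_t\, tw=x^{(s)}+(b'_s-b_s)sw.$$
Together with \eqref{E-cross}, this shows that $S_1\subseteq S_0(x')$, and that at the sites of $S_1$ both the equation and the test for membership in $S$ give the claimed answers. Now let $s\in S_0(x')\setminus S_1$. Then $s$ is more than $L+R$ away from $S_1$. If $\rho_s(x^{(s)})\le 2\gamma$, then \eqref{E-cross} gives $s\in S_0(x)$ and hence $s\in S_1$, a contradiction. Thus $\varphi(s^{-1}x^{(s)})=0=b'_s$, and $s$ fails the test. This proves the claim.

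It follows that $x$ is determined by $x^-=x-\sum_{s\in S(x)}b_s\, sw$ and the bits $(b_s)_{s\in S(x)}$, and that $S(x)=S(x^-)$. For a fixed $s$, flipping $b_s$ whenever $s\in S(x)$ is an involution of $X_f$ which fixes $x^-$. It is a piecewise translation, so it preserves Haar measure. Therefore the bits are independent and fair given $x^-$. Now apply Lemmas~\ref{L-Haar} and \ref{L-independent}.
\end{proof}

\section{Surgery} \label{S-surgery}

In this section we show that changing the wiring changes $X_F$ only by Bernoulli factors of finite entropy.

\subsection{Local changes}

Take $\ell$ such that $f$ is supported in $\Gamma_\ell$. A {\it local change} of a wiring $F$ alters it at a bounded number of sites. Here a site is altered if some $a_i^{\pm 1}$ acts differently on it, or if it is removed from the domain of the action. We shall use two kinds: composing the action of one generator with a transposition, and deleting a segment of fixed length as in Section~\ref{S-forest}.

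Consider a family of local changes indexed by a set $S$ of sites. Let $Q_s\subseteq \Gamma\times [n]$ consist of the coordinates at the sites within distance $\ell$, in the Schreier graph of $F$, of a site altered by the change $s$. We say the family is {\it $R$-separated} if distinct sets $Q_s$ are more than $R$ apart in this graph. Performing the changes in a subset $A\subseteq S$ then gives a wiring
$$F_A=F+\sum_{s\in A}E_s,$$
where $E_s$ is supported in $Q_s\times Q_s$. Both $|Q_s|$ and the entries of $E_s$ are uniformly bounded. Put
$$\alpha(i, s)=\sup_{A\subseteq S}\sum_j|(F_A^{-1}E_s)(i, j)|, \qquad \alpha(s', s)=\sum_{i\in Q_{s'}}\alpha(i, s).$$

\begin{lemma} \label{L-domination}
For large $R$, the sums $\sum_s\alpha(i, s)$ and $\sum_i\alpha(i, s)$ are bounded by a constant independent of $R$, and
$$\sum_{s'\neq s}\big(\alpha(s', s)+\alpha(s, s')\big)\le \epsilon(R),$$
where $\epsilon(R)\to 0$ as $R\to \infty$.
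\end{lemma}
\begin{proof}
In any $F_A$, a path between two different sets $Q_s$ has more than $R$ edges. Thus the path which starts at a given site and follows a word $t$ meets at most $1+|t|/R$ of these sets. As $A$ varies, it has at most $2^{1+|t|/R}$ possible endpoints. Hence the row and column sums of the matrix $\sup_A|F_A^{-1}(i, j)|$ are bounded by a constant multiple of $1+\sum_t\|(f^{-1})_t\|2^{|t|/R}$. Only the terms with $|t|>R$ contribute to entries linking different sets $Q_s$. Now use \eqref{E-decay}.
\end{proof}

From now on $R$ is large enough for this lemma. Let $I\subseteq S$ be finite and $A\subseteq S\setminus I$. Put $Q_I=\bigcup_{s\in I}Q_s$, $E_I=\sum_{s\in I}E_s$, and
$$P=-F_{A\cup I}^{-1}E_I, \qquad P'=F_A^{-1}E_I,$$
regarded as maps on $\Rb^{Q_I}$. For a bounded real vector $\tilde x$ with $\tilde x|_{Q_I}=\theta$ we have
\begin{align} \label{E-move}
F_{A\cup I}^{-1}F_A\tilde x=\tilde x+P\theta.
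\end{align}
The linear map $\Delta\theta=\theta+(P\theta)|_{Q_I}$ is invertible, with inverse $\theta'\mapsto \theta'+(P'\theta')|_{Q_I}$. All these maps depend continuously on $A$ in the product topology.

Call a compactly supported Lipschitz function $p\ge 0$ on $\Rb^{Q_I}$ a {\it partition of unity} if its integer translates sum to $1$. It then defines a probability distribution on the lifts of each point of $\Tb^{Q_I}$. We call $p$ a {\it weight} if both $p$ and $p'=|\det\Delta|^{-1}p\circ \Delta^{-1}$ are partitions of unity. For example,
\begin{align} \label{E-standard}
p(\theta)=\vol\{u\in [0, 1)^{Q_I}: \theta+\Delta^{-1}u\in [0, 1)^{Q_I}\}
\end{align}
is a weight, since $p'(\theta')=\vol\{u\in [0, 1)^{Q_I}: \Delta u-\theta'\in [0, 1)^{Q_I}\}$.

\begin{lemma} \label{L-move}
Let $p$ be a weight. Let $x$ be Haar distributed in $X_{F_A}$, and choose a lift $\theta$ of $x|_{Q_I}$ according to $p$. Then $x'=x+P\theta$ is Haar distributed in $X_{F_{A\cup I}}$. Given $x'$, the lift $\theta'=\Delta\theta$ of $x'|_{Q_I}$ is distributed according to $p'$, and $x=x'+P'\theta'$.
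\end{lemma}
\begin{proof}
The pairs $(x, \theta)$ form a locally compact group, as do the pairs $(x', \theta')$. By \eqref{E-move}, the map $(x, \theta)\mapsto (x', \theta')$ is an isomorphism of these groups. The law of $(x, \theta)$ has density $p(\theta)$ with respect to a Haar measure. So the law of $(x', \theta')$ has density $p'(\theta')$ with respect to a Haar measure, whose normalization is forced by the total mass.
\end{proof}

The lifts have to be selected using only finite entropy, and in a way which is stable under perturbation. Let $\omega(t)=C(t-t\log t)$ for $0\le t\le 1$ and $\omega(t)=C$ for $t\ge 1$, where $C$ is a large constant. This function is concave and nondecreasing, and $\int_0^1dt/\omega(t)=\infty$.

\begin{lemma} \label{L-select}
Consider partitions of unity $p$ on $\Rb^d$, with given bounds on $d$, the supports and the Lipschitz constants. There are a countable probability space $(\cK, \pi)$ of finite entropy and a rule which selects a lift $\theta$ of $y\in \Tb^d$, using $p$, an {\rm offset} $v\in [0, 1)^{d+1}$ and a {\rm seed} $\kappa\in \cK$, such that:
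\begin{enumerate}
\item for each fixed $v$ and a random seed, $\theta$ is distributed according to $p$;
\item if the same uniform offset and random seed are used for $(y, p)$ and $(\bar y, \bar p)$, then $\Eb\|\theta-\bar\theta\|\le \omega(\|y-\bar y\|+\|p-\bar p\|_\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider first a probability vector $(p_1, \dots, p_m)$ and $v_0\in [0, 1)$. Put $\cK=\Nb\times [m]$ and $\pi(j, i)=2^{-j}/m$. The points $v_0+p_1+\dots+p_l$ cut $\Tb$ into arcs of lengths $p_1, \dots, p_m$. Call the intervals $[k, k+1)/(m2^j)$ cells of level $j$, and declare the $m$ cells of level $0$ active. Among the $2m$ halves of the active cells of level $j-1$, declare $m$ active, taking those which contain a cut point and then the leftmost others. Label the remaining halves $(j, 1), \dots, (j, m)$ from left to right.

The labelled cells partition $\Tb$ up to a null set. The cell labelled $\kappa$ has length $\pi(\kappa)$ and lies in a single arc, and we let $\kappa$ select this arc. So the $l$-th arc is selected with probability $p_l$. The selection made by $(j, i)$ depends only on the integers $\lfloor m2^j(v_0+p_1+\dots+p_l)\rfloor$. Thus for uniform $v_0$, two vectors at $\ell^1$-distance $t$ lead to different selections with probability at most $\sum_j2^{-j}\min(1, m^22^jt)\le \omega(t)$.

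Now write $v=(v_0, v_1)$, and let $\hat y$ be the lift of $y$ in $v_1+[0, 1)^d$. Apply the above to the vector $(p(\hat y+k))_k$, where $k$ ranges over a large fixed box in $\Zb^d$, padding with zeros so that $m$ does not depend on $d$. Except with probability $d\|y-\bar y\|$, the lifts of $y$ and $\bar y$ are at distance $\|y-\bar y\|$. This gives (2) after enlarging $C$.
\end{proof}

\subsection{Infinitely many changes}

Let $Y_0$ be a mixing system. Suppose that the following are given over $Y_0$:
\begin{itemize}
\item a wiring $F$ for which the extension $X_F$ of $Y_0$ is mixing;
\item an $R$-separated family $S$ of local changes;
\item a partition $\cI$ of $S$ into {\it blocks} of bounded size, each attached to one of its sites;
\item for each $I\in \cI$ and $A\subseteq S\setminus I$ a weight $p_I^A$, continuous in $A$, with uniformly bounded supports and Lipschitz constants.
\end{itemize}
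Form $Y$ from $Y_0$ by giving each block an independent uniform {\it time} $t_I\in (0, 1)$ and two independent uniform offsets $v_I, v'_I$. Let $\cK^\cI$ be the extension of $Y$ by independent seeds $\kappa_I$, where $\cK$ is as in Lemma~\ref{L-select} for all the $p_I^A$ and $(p_I^A)'$. Define $P_I, \Delta_I$ and $p_I$ by taking for $A$ the union of the blocks with time less than $t_I$. Let $\chi$ be the expected value of $\log|\det\Delta_I|$ for the block attached to $e$, counted as $0$ if there is none. Put $\chi^\pm=\max(\pm\chi, 0)$.

\begin{proposition} \label{P-surgery}
There are lifts $\theta_I$, defined equivariantly on $X_F\times \cK^\cI$, with the following properties.
\begin{enumerate}
\item The lift $\theta_I$ is selected by Lemma~\ref{L-select}, using $p_I, v_I, \kappa_I$, for the point
$$y_I=\Big(x+\sum_{t_J<t_I}P_J\theta_J\Big)\Big|_{Q_I}.$$
It depends on the weights, offsets and seeds only of blocks with time at most $t_I$.
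\item There is an isomorphism over $Y$
$$X_F\times \cK^\cI\times B_{\chi^-}\longrightarrow X_{F_S}\times \cK^\cI\times B_{\chi^+}$$
whose first coordinate is $x'=x+\sum_IP_I\theta_I$. In particular $X_{F_S}$ is mixing.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a point of $Y_0$, and finite sets $\cI_k$ increasing to $\cI$. In the $k$-th {\it run} we perform only the blocks in $\cI_k$, in order of time, and obtain lifts $\theta^k_I$. We allow the starting point $x^k$ to depend on $k$, provided that $(x^k)_k$ is independent of the times, offsets and seeds and converges almost surely to $x$. Put
$$\Xi_I=\limsup_{k, l\to \infty}\Eb\big(\|\theta_I^k-\theta_I^l\| \,\big|\, \mbox{times}\big).$$
The lifts are uniformly bounded. The operators and weights of the $k$-th run converge, and the operators are dominated as in Lemma~\ref{L-domination}. The offset and seed of $I$ are independent of the points to which they are applied. By Lemma~\ref{L-select}(2), Jensen's inequality and dominated convergence,
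$$\Xi_I\le \omega\Big(\sum_{t_J<t_I}\alpha(I, J)\,\Xi_J\Big),$$
where $\alpha(I, J)=\sum_{s\in I, s'\in J}\alpha(s, s')$ has row sums bounded by some $C'$.

Put $G(t)=\sup_I\Eb(\Xi_I|t_I=t)$. On the event $t_J<t_I$, the quantity $\Xi_J$ does not depend on the value of $t_I$. Hence
$$\Eb(\Xi_J1_{t_J<t}|t_I=t)=\int_0^t\Eb(\Xi_J|t_J=\tau, t_I>\tau)\, d\tau\le \int_0^t\frac{G(\tau)}{1-\tau}\, d\tau.$$
So $G(t)\le \omega\big(C'\int_0^tG(\tau)(1-\tau)^{-1}d\tau\big)$, and Osgood's lemma gives $G=0$. Therefore $\theta_I^k$ converges in probability to some $\theta_I$. Interlacing two sequences of runs shows that the limit does not depend on $(\cI_k)$, and depends on $(x^k)$ only through $x$. Thus it is equivariant. By Lemma~\ref{L-select}(2) it satisfies (1).

Let $W$ be the factor of $X_F\times \cK^\cI$ generated by $Y$, $x$ and the lifts. It is mixing. In a finite run, given $Y$, $x$ and the lifts, the seeds are independent, and $\kappa_I$ has law $\pi$ conditioned on the set of seeds which select the observed lift. By Lemma~\ref{L-select}(2) these sets converge in $\pi$-measure, in probability. The limiting set has measure $p_I(\theta_I)$, which is almost surely positive. So the same description holds given $W$. The conditional entropy of $\kappa_I$ is $H(\pi)+\Eb\log p_I(\theta_I)$, and Lemma~\ref{L-independent} gives
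$$X_F\times \cK^\cI\cong_WB_c,$$
where $c$ is the average of this quantity per site.

Now reverse time. By Lemma~\ref{L-move} and induction, the $k$-th run has the same law as the backward run which starts from a Haar distributed point for the final wiring of that run, and undoes the blocks in $\cI_k$ in decreasing order of time, using the operators $P'$, the weights $p'$, the offsets $v'_I$ and new seeds. By Lemma~\ref{L-Haar} we can couple the starting points of the backward runs so that they converge almost surely to a Haar distributed point of $X_{F_S}$. The convergence argument above applies equally to the backward runs. Their limit has the same law as the forward limit, with $\theta'_I=\Delta_I\theta_I$. Thus $W$ is also a factor of $X_{F_S}\times \cK^\cI$. Since $p'_I(\theta'_I)=p_I(\theta_I)/|\det\Delta_I|$, we get
$$X_{F_S}\times \cK^\cI\cong_WB_{c-\chi}.$$
Comparing the two isomorphisms proves (2).
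\end{proof}

\section{Bernoullicity} \label{S-Bernoulli}

In this section we write $X=X_f$. The key fact is the following.

\begin{proposition} \label{P-relative}
We have $h>0$ and $X\cong_ZB_h$.
\end{proposition}

We first explain how it gives the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{T-main} and Corollaries~\ref{C-classification} and \ref{C-subgroup}]
If $X_f=\{0\}$, then $f$ is invertible in $M_n(\Zb\Gamma)$ and $\log\det f=0$ by the entropy formula \cite{Hayes16}, so there is nothing to prove. For free groups of finite rank at least $2$, Theorem~\ref{T-main} follows from Propositions~\ref{P-direct} and \ref{P-relative} and Theorem~\ref{T-cancel}. For rank $1$ the action is mixing by the proof of Lemma~\ref{L-Haar}, and the result is classical \cite{Lind77, MT78}.

If $f$ is supported in a subgroup $\Gamma'$, then so is $f^{-1}$, and $X_f$ is a product, over the cosets of $\Gamma'$, of copies of the corresponding $\Gamma'$-action. An isomorphism with a Bernoulli $\Gamma'$-action can be applied on every coset. This gives Theorem~\ref{T-main} in infinite rank, as well as Corollary~\ref{C-subgroup}. Corollary~\ref{C-classification} follows from the classification of Bernoulli actions \cite{Stepin75, Bowen10}.
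\end{proof}

We prove Proposition~\ref{P-relative} first with an additional Bernoulli factor on both sides. We then make this factor small, and finally remove it.

\subsection{A stable isomorphism}

\begin{lemma} \label{L-stable}
We have $h>0$, and $X\times B_K\cong_ZB_{K+h}$ for some finite $K$.
\end{lemma}
\begin{proof}
The full group of an ergodic automorphism is simple \cite{Eigen81}, and hence is generated by involutions. Applying this to the action of $a_i$ on $Z$, we can write right multiplication by $a_i$ as a finite product of random involutions of the set $\Gamma$. So the standard wiring can be turned into the trivial action by finitely many steps, each of which composes the action of one generator with an involution $\iota$.

For such a step, consider the graph formed by the Schreier graphs before and after it and the edges $\{s, \iota s\}$. It has bounded degree. Thus the transpositions of $\iota$ can be measurably divided into finitely many classes, with those in one class as far apart as we like in this graph \cite{KST99}. Apply Proposition~\ref{P-surgery} to one class at a time, with blocks of size one and the weights \eqref{E-standard}. For the trivial action, $X_F$ is the full shift over the finite kernel of $\sum_tf_t$ on $\Tb^n$. Using Lemma~\ref{L-independent} for the seeds, we obtain $X\times B_K\cong_ZB_{K'}$ for some finite $K$ and $K'$.

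It follows that $X\times B_{K+1}\cong B_{K'+1}$. The sofic entropy of $X$ is $h$ \cite[Theorem 1.1]{Hayes16}. Since $X$ is expansive it has a finite generating partition, and so taking the product with $B_c$ adds $c$ to its sofic entropy \cite{Bowen10}. Hence $K'=K+h$. Finally, nontrivial factors of Bernoulli actions have positive sofic entropy \cite{Kerr14}, so $h>0$.
\end{proof}

Applying this isomorphism along an induced forest gives
\begin{align} \label{E-forest stable}
X\times B_K\cong_ZB_{K+h} \ \Longrightarrow \ X^D\times B_{(1-\delta)K}\cong_ZB_{(1-\delta)(K+h)}
\end{align}
for every random set $D$ of density $\delta<1$.

\subsection{Extracting bits}

The next proposition extracts independent bits from $X$. It uses an auxiliary system $B_\epsilon$, which may be arbitrarily small and has almost no effect on the outcome.

\begin{proposition} \label{P-extract}
For every $\eta>0$ there are random sets $S\subseteq D$ over $Z$, of densities $0<\sigma\le \delta\le \eta$ with $\delta h>\sigma\log 2$, such that the following holds. For every $\eta'>0$ there is a measurable function $\phi$ on $X\times Z^2$ such that, for every $\epsilon>0$, there is an isomorphism over $Z^2$
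\begin{align*}
X\times B_\epsilon&\longrightarrow X^D\times \{0, 1\}^S\times B_{\epsilon+\delta h-\sigma\log 2},\\
(x, \,\cdot\,)&\longmapsto (x', b, \,\cdot\,),
\end{align*}
with $x'^\circ\approx_\eta x$ and $(x'^\circ, b)\approx_{\eta'}\phi(x, z)$.
\end{proposition}

Here $S$ and $D$ depend on the first copy of $Z$, and $b$ consists of independent fair bits on $S$, extended by a blank symbol. It is essential that $\phi$ does not depend on $\epsilon$.

Fix $m$ with $mh>\log 2$. The change of the standard wiring at a site $s$ deletes $s, sa, \dots, sa^{m-1}$, passing to the induced action. It places ${\rm diag}(2, 1, \dots, 1)$ at $s$ and the identity matrix at the other deleted sites. Let $S$ be a random set of positive density $\sigma$ for which these changes are $R$-separated, and let $D$ be the set of deleted sites. Then $\delta=m\sigma$ tends to $0$ as $R\to \infty$, and
$$X_{F_S}=X^D\times \{0, 1/2\}^S.$$
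We have $Q_s=sQ$ for a fixed set $Q$. Put $d=|Q|$.

For any $A\subseteq S\setminus \{s\}$, the orbit of $s$ in $F_A$ is a copy of the Cayley tree, in which we are deleting the same segment. So the matrix $\Delta$ of the single change $s$ is independent of $s$, $A$ and $R$. Apply Proposition~\ref{P-surgery} with blocks of size one. Comparing the result with Lemma~\ref{L-stable} and \eqref{E-forest stable}, and using \eqref{E-invariant}, we find that
\begin{align} \label{E-determinant}
\log|\det\Delta|=mh-\log 2>0.
\end{align}

Put $\lambda=|\det\Delta|^{-1/d}<1$. The matrix $\lambda\Delta$ is a product of elementary shears and a sign change. Performing these modulo $1$ gives a volume-preserving bijection $\psi$ of $\Tb^Q=[0, 1)^Q$, which is affine with linear part $\lambda\Delta$ on each of finitely many convex polytopes.

We now construct weights which are almost deterministic. The randomness used at one site is handed on to the next in a {\it register}, which gradually forgets its initial value. Consider an ordered block $I=(s_1, \dots, s_N)$ and a set $A\subseteq S\setminus I$. Let $P_{s_j}$ be the operator of the change $s_j$ when the changes in $A\cup \{s_1, \dots, s_{j-1}\}$ have been made. Start with $y\in \Tb^{Q_I}$ and a register $u\in \Tb^Q$, and do the following for $s=s_1, \dots, s_N$ in turn.
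\begin{enumerate}[(i)]
\item Choose $w, w'\in [0, 1)^Q$ uniformly. Let $\hat u$ be the lift of $u$ in $w+[0, 1)^Q$. Let $\vartheta_s$ be the lift of $y|_{Q_s}$ for which $\vartheta_s+\Delta^{-1}\hat u\in w'+[0, 1)^Q$. Replace $y$ by $y+(P_s\vartheta_s)|_{Q_I}$, and $u$ by $\vartheta_s+\Delta^{-1}\hat u$ modulo $1$.
\item Translate $u$ by a uniform element of $\Tb^Q$, and apply $\psi$.
\item With probability $q$, translate $u$ by a uniform element, and then apply a uniformly random permutation of the $M^d$ subcubes of side $1/M$.
\end{enumerate}
The constants $q$ and $M$ are chosen below. All the random choices are independent, and we call them the {\it noise} of $I$. Write $\Theta(y, u)=(\vartheta_s)_{s\in I}$. These lifts are bounded independently of $N$ and $R$. They correspond to a single lift $\theta$ of the initial $y$ through the triangular relations
$$\vartheta_{s_j}=\Big(\theta+\sum_{i<j}P_{s_i}\vartheta_{s_i}\Big)\Big|_{Q_{s_j}},$$
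and \eqref{E-move} gives $P_I\theta=\sum_{s\in I}P_s\vartheta_s$. For fixed noise, let $p_I^A(\theta)$ be the volume of the set of initial registers which produce $\theta$ from $y=\theta$ modulo $1$.

\begin{lemma} \label{L-chain weight}
The functions $p_I^A$ are weights and depend continuously on $A$. Their supports and Lipschitz constants are bounded in terms of $N$, uniformly in the noise.
\end{lemma}
\begin{proof}
The translates of $p_I^A$ sum to $1$ by definition. The set of registers producing a given $(\vartheta_s)$ is a disjoint union of boundedly many convex polytopes. Their facet normals belong to a fixed finite set, and their facet positions are affine in $(\vartheta_s)$ with bounded slopes. So its volume is Lipschitz. The dependence on $A$ is only through the triangular relations.

Step (i) is a bijection of $\Tb^{Q_I}\times \Tb^Q$. Indeed, the new register determines $\vartheta_s+\Delta^{-1}\hat u$, and hence $\Delta\vartheta_s+\hat u$. Since $\Delta\vartheta_s$ lifts the new $y|_{Q_s}$, we recover $\hat u$ and $\vartheta_s$. The Jacobian is $\det\Delta\cdot \det\Delta^{-1}=1$. Steps (ii) and (iii) also preserve volume. Thus if $(y, u)$ is uniform, then so is the final $y$, which is $\Delta_I\theta$ modulo $1$. As $\Delta_I\theta$ has density $(p_I^A)'$, this function is a partition of unity.
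\end{proof}

\begin{lemma} \label{L-forget}
There are $q$, $M$ and $L$ such that for all large $R$, all $N$, and all $y, \bar y, u, \bar u$, the lifts $\vartheta=\Theta(y, u)$ and $\bar\vartheta=\Theta(\bar y, \bar u)$ computed with the same noise satisfy
$$\Eb\sum_{s\in I}\|\vartheta_s-\bar\vartheta_s\|\le L\Big(1+\sum_{s\in I}\|(y-\bar y)|_{Q_s}\|\Big).$$
\end{lemma}
\begin{proof}
In this proof $C$ denotes constants depending only on $\Delta$ and $\psi$. Consider the steps at one site $s$. Let $t$ be the distance between the two registers before these steps, and $\beta$ the distance between the two current states on $Q_s$.

Because of the uniform translations, outside an event of probability at most $C(t+\beta)$ the two computations meet no discontinuity in (i) and (ii). In that case $\|\vartheta_s-\bar\vartheta_s\|=\beta$, and the registers after (ii) are at distance at most $\lambda t+C\beta$. In particular,
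\begin{align} \label{E-lift error}
\Eb\|\vartheta_s-\bar\vartheta_s\|\le C(t+\beta).
\end{align}
Take $0<c<1$ with $\lambda+Cc<1$, and measure the distance between registers by $\varrho=\min(1, t/c)\ge t$. If $t\le c$, then after (ii) the expected value of $\varrho$ is at most $(\lambda+Cc)\varrho+2C\beta/c$.

Take $M\ge 4/c$. The shuffle in (iii), when performed, multiplies the expected value of $\varrho$ by at most $1+dM$. Also, with probability at least $M^{-d}$ it puts the two registers in equal or adjacent subcubes, where $\varrho\le 1/2$. Take $q>0$ with $(1+qdM)(\lambda+Cc)<1$. Treating the cases $t\le c$ and $t>c$ separately, we get constants $\lambda'<1$ and $C'$ such that the expected value of $\varrho$ after (iii) is at most $\lambda'\varrho+C'\beta$.

Summing this recursion and using \eqref{E-lift error}, we obtain
$$\Eb\sum_{s\in I}\|\vartheta_s-\bar\vartheta_s\|\le \frac{L}{2}\Big(1+\Eb\sum_{s\in I}\beta_s\Big),$$
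with $L$ independent of $N$ and $R$, where $\beta_s$ is the value of $\beta$ at $s$. Finally,
$$\beta_s\le \|(y-\bar y)|_{Q_s}\|+\sum_{s'\in I\setminus \{s\}}\alpha(s, s')\|\vartheta_{s'}-\bar\vartheta_{s'}\|.$$
The lemma follows from Lemma~\ref{L-domination} once $L\epsilon(R)\le 1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-extract}]
Take $R$ large, with $L\epsilon(R)\le 1/2$. Using the second copy of $Z$, partition $S$ into ordered blocks of size $N$, and give each block its time, offsets and noise. Let $Y^{(0)}$ be the factor generated by all these data except the noise.

First apply Proposition~\ref{P-surgery} to all the blocks, with the weights of Lemma~\ref{L-chain weight} and with seeds read from an unused part of $Z^2$. This {\it reference run} produces lifts $\bar\vartheta_s$ and a point $\bar x'\in X_{F_S}$ which are functions of $(x, z)$. Let $\phi(x, z)$ be the corresponding pair $(x'^\circ, b)$.

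Now let $\epsilon>0$. Divide $(0, 1)$ into $k$ equal intervals, and the blocks accordingly into $k$ batches. For large $k$, the seeds of one batch have entropy less than $\epsilon$ per site. Let $Y^{(j)}$ be generated by $Y^{(0)}$ and the noise of the first $j$ batches. For $j=1, \dots, k$ in turn, do the following. Split the seeds of the $j$-th batch off the current Bernoulli factor, using Lemma~\ref{L-independent} over $Y^{(0)}$. Apply Proposition~\ref{P-surgery} to this batch over $Y^{(j)}$, rescaling its times. Then merge the resulting seeds and $B_\chi$ back into the Bernoulli factor.

By \eqref{E-determinant}, each batch has $\chi=(\delta h-\sigma\log 2)/k>0$. So the Bernoulli factor never shrinks, and the composition is an isomorphism of the required form. It produces lifts $\vartheta_s$ and the point $x+\sum_sP_s\vartheta_s$ of $X_{F_S}$, with the same operators $P_s$ as in the reference run. By Lemma~\ref{L-domination} and mass transport, each coordinate of this point differs from that of $x$ by at most a constant times $\sigma$ on average. The constant does not depend on $R$, $N$ or $k$. Thus $x'^\circ\approx_\eta x$ if $R$ was chosen large enough.

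It remains to compare the two runs. Condition on $Y^{(0)}$ and fix a block $I$. Let $y$ and $\bar y$ be the states on $Q_I$ just before $I$ is performed in the two runs. By the choice of the factors $Y^{(j)}$ and Proposition~\ref{P-surgery}(1), the pair $(y, \bar y)$ is independent of the noise of $I$. Given $y$ and the noise, $(\vartheta_s)_{s\in I}$ has the law of $\Theta(y, u)$ with $u$ uniform. The same holds for the reference run. Apply Lemma~\ref{L-forget} three times, to compare $\vartheta$ with $\Theta(y, 0)$, this with $\Theta(\bar y, 0)$, and this with $\bar\vartheta$. We get
$$\Eb\sum_{s\in I}\|\vartheta_s-\bar\vartheta_s\|\le 3L+L\sum_{s\in I}\sum_{s'\notin I}\alpha(s, s')\,\Eb\|\vartheta_{s'}-\bar\vartheta_{s'}\|.$$
Remove the conditioning, and put $\mathcal E=\Eb(1_{e\in S}\|\vartheta_e-\bar\vartheta_e\|)$. Mass transport gives $\mathcal E\le 3L\sigma/N+L\epsilon(R)\mathcal E$, whence $\mathcal E\le 6L\sigma/N$.

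The two final points differ by $\sum_sP_s(\vartheta_s-\bar\vartheta_s)$. Each coordinate of this has expected size at most a constant times $\mathcal E$. Taking $N$ large in terms of $\eta'$ completes the proof. Neither $N$ nor $\phi$ depends on $\epsilon$.
\end{proof}

\begin{lemma} \label{L-small}
For every $\epsilon>0$ we have $X\times B_\epsilon\cong_ZB_{\epsilon+h}$.
\end{lemma}
\begin{proof}
Fix $D$ as in Proposition~\ref{P-extract}. If the assertion holds for $\epsilon=K$, then by that proposition and \eqref{E-forest stable},
$$X\times B_{(1-\delta)K}\cong_ZX^D\times B_{(1-\delta)K+\delta h}\cong_ZB_{(1-\delta)K+h}.$$
Start from Lemma~\ref{L-stable} and iterate. The assertion for one value of $\epsilon$ clearly implies it for all larger values.
\end{proof}

\subsection{Removing the auxiliary factor}

\begin{proof}[Proof of Proposition~\ref{P-relative}]
Put $B=B_h$ and $Y=Z^\Nb$. For $\epsilon>0$ consider the isomorphisms $X\times B_c\to B\times B_c$ with $c\le \epsilon$ which are defined over finitely many coordinates of $Y$. Let $\cJ(\epsilon)$ be the set of laws they induce on $X\times B\times Y$. By Lemma~\ref{L-small}, the compact set $\cJ=\bigcap_{\epsilon>0}\overline{\cJ(\epsilon)}$ is nonempty. We check the hypothesis of Lemma~\ref{L-Baire}.

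Let $(U, V)$ be $(X, B)$ or $(B, X)$, let $\nu\in \cJ$, and let $\eta>0$. Take $S$ and $D$ as in Proposition~\ref{P-extract}, with $\delta$ so small that $w^\circ\approx_\eta w$ for every random configuration $w$ on $\Gamma$. That proposition then also holds for $B$ in place of $X$, with the same $S$ and $D$: restrict to $\Gamma\setminus D$, and recode the symbols on $D$ by Lemma~\ref{L-independent}.

Choose an isomorphism $\Phi: U\times B_c\to V\times B_c$ over the first $k$ coordinates of $Y$, with $c\le \sigma\log 2$, whose law is within $\eta$ of $\nu$. We may take $k$ so large that the later coordinates contribute at most $\eta$ to the metric. Let $S$ and $D$ be defined by the $(k+1)$-th coordinate. Over this coordinate, split $(B_c)^D$ off $\{0, 1\}^S$ as a direct factor. Then $\Phi^D$ gives an isomorphism
\begin{align} \label{E-middle}
U^D\times \{0, 1\}^S\longrightarrow V^D\times \{0, 1\}^S, \qquad (u', b)\longmapsto (v', \,\cdot\,),
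\end{align}
over the first $k+1$ coordinates. Here $v'^\circ$ is a measurable function of $(u'^\circ, b, y)$. Choose a continuous map $\Psi$ with $v'^\circ\approx_\eta\Psi(u'^\circ, b, y)$. Then choose $\eta'$ so small that changing $(u'^\circ, b)$ by $\eta'$ on average changes $\Psi$ by at most $\eta$ on average. Let $\phi$ be given by Proposition~\ref{P-extract} for $U$ and this $\eta'$, using the coordinates $k+1$ and $k+2$.

For any $\epsilon>0$, compose the isomorphism of Proposition~\ref{P-extract} for $U$, the isomorphism \eqref{E-middle}, and the inverse of the isomorphism of Proposition~\ref{P-extract} for $V$. The result is an isomorphism $U\times B_\epsilon\to V\times B_\epsilon$, whose law $\nu_\epsilon$ belongs to $\cJ(\epsilon)$. Under it we have $u\approx_\eta u'^\circ$ and
$$v\approx_\eta v'^\circ\approx_\eta \Psi(u'^\circ, b, y)\approx_\eta \Psi(\phi(u, y), y).$$
Conditioned on $e\notin D$, the joint law of $u'^\circ$, $v'^\circ$ and the first $k$ coordinates of $y^\circ$ is the one given by $\Phi$. Hence $\nu_\epsilon$ is within $C\eta$ of $\nu$ for an absolute constant $C$.

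Let $\nu'$ be a limit point of $\nu_\epsilon$ as $\epsilon\to 0$. Then $\nu'\in \cJ$, and $\nu'$ is within $C\eta$ of $\nu$. Neither the function $\Psi(\phi(u, y), y)$ nor the law of $(u, y)$ depends on $\epsilon$. So $v$ is within $3\eta$ of this function under $\nu'$ as well. Lemma~\ref{L-Baire} now gives $X\cong_YB$, and $Y\cong Z$. The inequality $h>0$ was shown in Lemma~\ref{L-stable}.
\end{proof}

\end{document}
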